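\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\colim}{colim}
\renewcommand\AA{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\CC{\mathbb{C}}
\newcommand\Sph{\mathbb{S}}
\newcommand\bE{\mathbf{E}}
\newcommand\tE{\widetilde{\mathbf{E}}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
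\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}

\begin{document}

\title{An equivariant version of the Euler class splitting theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any finite group acting on a smooth affine variety over a field of characteristic zero. We prove that an equivariant vector bundle in the metastable range has a nowhere vanishing invariant section if and only if its Euler class in equivariant stable motivic cohomotopy vanishes. In a slightly smaller range we classify these sections up to algebraic homotopy. We also prove an equivariant version of Murthy's theorem on top Chern classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the splitting problem for equivariant vector bundles on smooth affine varieties. For every finite group we show that, in the metastable range, the equivariant Euler class is the only obstruction to splitting off a trivial line bundle. We also show that the gap condition in the definition of this range is sharp.

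\subsection{The splitting problem}
Let $k$ be a field of characteristic zero. The following is one of the main geometric results of motivic homotopy theory.

\begin{theorem}[Murthy, Morel, Asok--Bachmann--Hopkins]\label{thm:classical}
Let $E$ be a vector bundle of rank $r$ on a smooth affine $k$-variety $X$ of dimension $d$.
\begin{enumerate}
\item If $k$ is algebraically closed and $r=d$, then $E$ has a nowhere vanishing section if and only if $c_d(E)=0$ in $\CH_0(X)$.
\item If $d\le 2r-3$, then $E$ has a nowhere vanishing section if and only if its Euler class in stable motivic cohomotopy vanishes.
\end{enumerate}
\end{theorem}

Part (1) is Murthy's theorem \cite{Murthy}. For $r=d$, part (2) goes back to Morel \cite[Chapter 8]{Morel}, who uses Chow--Witt groups. In general it follows from the motivic Freudenthal theorem \cite{ABH} by obstruction theory. That theory has two geometric foundations. Gabber's presentation lemma controls homotopy sheaves. Lindel's theorem on vector bundles over $X\times\AA^1$ \cite{Lindel} turns motivic sections into algebraic ones \cite{AHW1,AHW2}.

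\subsection{The equivariant setting}
Bachmann \cite{Bachmann} proved Gabber's lemma for actions of $C_2$, and proposed extending it, together with its consequences, to other groups. Belfiori \cite{Belfiori} proved it for cyclic $p$-groups over infinite perfect fields with enough roots of unity, and showed that it fails for all other finite abelian groups. The second foundation fails as well: equivariant vector bundles on a representation of a finite group need not be trivial \cite{MP}. We extend Theorem \ref{thm:classical} to all finite groups by finding substitutes for both.

Let $E$ be an equivariant vector bundle on a $G$-scheme $X$. In the equivariant stable motivic homotopy category $\SH^G(X)$ of \cite{Hoyois}, put $\Sph^E=\Sigma^\infty\Th(E)$. The \emph{Euler class} $e(E)$ is defined by the cofiber sequence
\begin{equation}\label{eq:euler}
\Sigma^\infty_+(E\setminus0)\longrightarrow\Sph\xrightarrow{\ e(E)\ }\Sph^E .
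\end{equation}
Let $\cN(X)$ be the space of sections of the first map, or equivalently of null-homotopies of $e(E)$. If it is nonempty, then $\pi_0\cN(X)$ is a torsor under the twisted cohomotopy group $[\Sph,\Sigma^{-1}\Sph^E]$. A nowhere vanishing invariant section $\sigma$ of $E$ defines a point $\gamma_\sigma$ of $\cN(X)$.

\begin{definition}\label{def:range}
Let $X$ be smooth. For $x\in X$ with geometric stabilizer $G_x$, let $d_x$ be the dimension of the component of $X^{G_x}$ containing $x$, and let $r_x=\dim E_x^{G_x}$. We call $E$ \emph{metastable} if for every $x$:
\begin{enumerate}
\item[\textbf{(M1)}] $d_x\le 2r_x-3$;
\item[\textbf{(M2)}] $d_x\le\dim E_x^J-2$ for every proper subgroup $J\subsetneq G_x$.
\end{enumerate}
We call $E$ \emph{strictly metastable} if all these inequalities are strict.
\end{definition}

We refer to (M2) as the \emph{gap condition}. The two conditions are analogous to the hypotheses of the equivariant suspension theorem in topology \cite[II.2.10]{tomDieck}. See \cite{KW} for the corresponding topological obstruction theory. For example, suppose that $G$ acts freely outside finitely many points and that $r_x\ge2$ at those points. Then $E$ is metastable as soon as $\dim X\le2\operatorname{rk}E-3$.

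\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $G$ be a finite group, let $X$ be a smooth affine $G$-scheme over $k$, and let $E$ be a metastable equivariant vector bundle on $X$.
\begin{enumerate}
\item Every element of $\pi_0\cN(X)$ is the class of $\gamma_\sigma$ for some nowhere vanishing invariant section $\sigma$. In particular, $E\simeq\cO_X\oplus E'$ equivariantly for some $E'$ if and only if $e(E)=0$.
\item Suppose that $E$ is strictly metastable. Two nowhere vanishing invariant sections have the same class in $\pi_0\cN(X)$ if and only if they are the values at $0$ and $1$ of a nowhere vanishing invariant section over $X\times\AA^1$.
\end{enumerate}
\end{theorem}

For the trivial group, part (1) recovers Theorem \ref{thm:classical}.(2). In top rank over an algebraically closed field, the method gives a criterion that involves only ordinary Chern classes. For a subgroup $H$, write $E^H$ for the subbundle of $H$-invariants of $E|_{X^H}$.

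\begin{theorem}\label{thm:murthy}
Let $k$ be algebraically closed, and let $E$ be an equivariant vector bundle on a smooth affine $G$-scheme $X$. Suppose that $r_x\ge d_x$ and $(r_x,d_x)\ne(1,1)$ for all $x$. Suppose also that no component of a fixed locus $X^H$ is a divisor in a component of another fixed locus. The following are equivalent:
\begin{enumerate}
\item $E$ has a nowhere vanishing invariant section;
\item for every subgroup $H$, the vector bundle $E^H$ on $X^H$ has a nowhere vanishing section;
\item for every subgroup $H$, the top Chern class of $E^H$ vanishes in $\CH^*(X^H)$.
\end{enumerate}
\end{theorem}

The hypothesis $r_x\ge d_x$ always holds for the tangent bundle. So if no fixed component is a curve or a divisor in another one, then $X$ has a nowhere vanishing invariant vector field exactly when every $X^H$ has a nowhere vanishing vector field.

Neither theorem survives when the gap drops to one.

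\begin{theorem}\label{thm:sharp}
Let $k=\CC$, $G=C_2$ and $d\ge4$. There are a smooth affine $G$-variety $X$ of dimension $d$ and an equivariant bundle $E$ of rank $d$ such that:
\begin{enumerate}
\item $d_x=r_x=d-1$ on $X^G$, so that \textup{(M1)} holds and \textup{(M2)} fails by one;
\item $e(E)=0$, and all Chern classes of $E$ and $E^G$ vanish;
\item every invariant section of $E$ has a zero.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} applies to bundles on representations even though they may be nontrivial.

\begin{corollary}
A metastable equivariant vector bundle on a representation of a finite group splits off a trivial line bundle.
\end{corollary}

\begin{proof}
The bundle is stably pulled back from the origin \cite{BH}, so $\Sph^E$ is pulled back from the origin. By homotopy invariance, $e(E)$ vanishes if its restriction to the origin does. This is the case because $E_0^G\neq0$.
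\end{proof}

\subsection{Proof-sketch of the main theorem}
We build the section one isotropy stratum at a time, beginning with the largest stabilizers. On the quotient of the new stratum the problem is non-equivariant, and \cite{ABH} applies. Two difficulties arise along the boundary of the stratum, where $X/G$ is in general singular.

First, we need the connectivity of certain $G$-spectra on henselian local schemes. The tom Dieck splitting gives it only on orbits over fields, and this is where Gabber's lemma would normally be used. We use instead an equivariant Noether normalization that holds for every finite group (Proposition \ref{prop:finite}), followed by a trace argument in the spirit of Ojanguren and Panin \cite{OP}.

Second, we must glue local sections along homotopies without Lindel's theorem. We allow only homotopies along which the quotient bundle stays constant. These satisfy Nisnevich descent, by an \'etale form of Quillen's patching theorem (Proposition \ref{prop:patch}).

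\subsection{Outline of the paper}
Theorem \ref{thm:sharp} is proved in \S\ref{sec:failure}, with the help of one lemma from \S\ref{sec:prelim}. The results that we quote are collected in \S\ref{sec:prelim}. The finite morphisms are constructed in \S\ref{sec:finite} and applied in \S\ref{sec:local}. Patching is treated in \S\ref{sec:patch}. Theorems \ref{thm:main} and \ref{thm:murthy} are proved in \S\ref{sec:proof}.

\subsection{Notation and conventions}
The field $k$ has characteristic zero and $G$ is a finite group. Taking invariants is exact, so invariant sections extend from closed invariant subschemes of affine $G$-schemes. For a point $x$, the group $G_x$ consists of the elements that fix $x$ and act trivially on $\kappa(x)$. We write $X^h_{Gx}$ for the henselization of $X$ along the orbit of $x$. An \emph{orbit} is a $G$-scheme $q$, finite \'etale over a finitely generated field extension $K$ of $k$, with $q/G=\Spec K$.

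A space is \emph{$n$-connective} if it is $(n-1)$-connected; thus $0$-connective means nonempty. Fibers are homotopy fibers unless stated otherwise. A \emph{sheaf on $Y$} is a sheaf of spaces on the small Nisnevich site of $Y$. Its stalks are taken at all points $y$ of \'etale $Y$-schemes, and $\delta(y)$ denotes the transcendence degree of $\kappa(y)$ over $k$. We write $\Delta^n\simeq\AA^n$ for the algebraic simplex.

\section{Failure outside the gap range}\label{sec:failure}

We will use several times that $\CH_0$ of a smooth affine variety of dimension at least two over an algebraically closed field is uniquely divisible. This is a consequence of Roitman's theorem; see \cite{BMS,Murthy}.

\begin{lemma}\label{lem:row}
For $n\ge3$ there are a smooth affine complex variety $B$ of dimension $n$ and a morphism $B\to\AA^{n+1}\setminus0$ that is not $\AA^1$-homotopic to a constant.
\end{lemma}

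\begin{proof}
Let $B$ be an affine open subset of an abelian variety. By the theorem of Mumford and Roitman \cite{Roitman} there is a nonzero $z\in\CH_0(B)$, and it has infinite order. Choose a countable field $k_0\subset\CC$ over which $B$ and $z$ are defined, and choose $u\in\CC$ transcendental over $k_0$. Over $k_0(u)$, the class $z\cdot\{u\}\in H^n(B,\mathbf K^M_{n+1})$ has residue $\pm z$ at $u=0$, so it has infinite order. Field extensions have torsion kernel on these groups, so the class is nonzero over $\CC$.

By \cite{Morel,AHW2}, the homotopy classes of morphisms $B\to\AA^{n+1}\setminus0$ form the group $H^n(B,\mathbf K^{MW}_{n+1})$. This group surjects onto $H^n(B,\mathbf K^M_{n+1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $\tau_1\colon B\to\AA^d\setminus0$ as in Lemma \ref{lem:row}, with $n=d-1$, and let $\tau_0$ be a constant map. Set
\[
X=B\times\{z^2=t(1-t)\},\qquad \tau=(1-t)\tau_0+t\tau_1,\qquad E=\cO_X^d+\cO_X\cdot\tau/z,
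\]
where $G$ changes the sign of $z$. Then $X/G=B\times\AA^1$ and $X^G=B\times\{0,1\}$. Since $\tau$ has no zero on $X^G$, the sheaf $E$ is a vector bundle, and $E^G=\cO_{X^G}^d/\tau$. This gives (1).

The bundle $E^G$ is stably free. So is $E$, because $E/\cO_X^d\simeq\cO_X/z$. Hence their Chern classes vanish. By Murthy's theorem $E^G$ has a nowhere vanishing section, which extends to an invariant section of $E$. Lemma \ref{lem:top} below then gives $e(E)=0$. This proves (2).

An invariant section of $E$ is a morphism $\sigma\colon B\times\AA^1\to\AA^d$. Suppose that it has no zero as a section of $E$. Then $\sigma$ avoids the origin, and $\sigma(-,i)$ is nowhere proportional to $\tau_i$ for $i=0,1$. Linear interpolation gives homotopies $\tau_0\sim\sigma(-,0)\sim\sigma(-,1)\sim\tau_1$ in $\AA^d\setminus0$, a contradiction.
\end{proof}

\section{Preliminaries on equivariant motivic spectra}\label{sec:prelim}

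For $F\in\SH^G(X)$ and a $G$-scheme $T\to X$, let $F(T)$ be the spectrum of maps from the unit to the pullback of $F$ in $\SH^G(T)$. We use the following results of Hoyois \cite{Hoyois} and of Gepner and Heller \cite{GH}.

\begin{enumerate}
\item[\textbf{(S1)}] The functor $F(-)$ is a Nisnevich sheaf and is invariant under equivariant vector bundles. If $F$ vanishes outside a closed invariant subscheme $Z$, then $F(T)\simeq F(T\times_XZ)$. Thom spectra are invertible. Homotopy purity holds for smooth closed pairs, naturally in \'etale maps. For a finite \'etale $\rho$ we have $\rho_\sharp\simeq\rho_*$.
\item[\textbf{(S2)}] We have $\SH^G(G\times^HT)\simeq\SH^H(T)$. If $G$ acts freely on $T$, then $\SH^G(T)\simeq\SH(T/G)$.
\item[\textbf{(S3)}] A \emph{family} $\cP$ is a set of subgroups closed under conjugation and passage to subgroups. The presheaf $\bE\cP$ takes the value $*$ on smooth schemes with all geometric stabilizers in $\cP$, and is empty otherwise. As a motivic space it is stable under base change. We write $\tE\cP$ for the cofiber of $\bE\cP_+\to S^0$, and $\bE G$ for $\bE\{e\}$.
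\item[\textbf{(S4)}] (Geometric fixed points.) Let $H$ be a normal subgroup acting trivially on $T$, and let $\cP$ consist of the subgroups not containing $H$. Then $(\tE\cP\wedge\Sigma^\infty\cX)^H\simeq\Sigma^\infty(\cX^H)$ in $\SH^{G/H}(T)$, naturally in the pointed motivic $G$-space $\cX$ over $T$.
\item[\textbf{(S5)}] (The tom Dieck splitting.) For a pointed motivic $G$-space $\cX$ over a field $K\supseteq k$,
\[
(\Sigma^\infty\cX)^G\simeq\bigoplus_{(J)}\Sigma^\infty\big((\bE W_J)_+\wedge_{W_J}\cX^J\big)\quad\text{in }\SH(K).
\]
The sum is over conjugacy classes of subgroups, and $W_J=N_G(J)/J$.
\end{enumerate}

As in the non-equivariant case, compactness of the generators implies that $F(-)$ takes cofiltered limits with affine transition maps to colimits.

Given $E$ on $X$ and a family $\cP$, let $\cN_\cP(T)$ be the fiber over $1$ of
\[
\Omega^\infty\big(\tE\cP\wedge\Sigma^\infty_+(E\setminus0)\big)(T)\longrightarrow\Omega^\infty(\tE\cP\wedge\Sph)(T).
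\]
This is an $\AA^1$-invariant Nisnevich sheaf on $G$-schemes over $X$, and $\cN_\emptyset=\cN$. A nowhere vanishing invariant section over $T$ defines a point of $\cN_\cP(T)$, naturally in $T$ and $\cP$. By (S1), it suffices that the section be given on a closed subscheme outside which all stabilizers lie in $\cP$.

Suppose that $\cP'\supset\cP$ is a family obtained by adding the conjugacy class of one subgroup $H$. Let $D_H$ be the cofiber of $\bE\cP_+\to\bE\cP'_+$, so that $D_H\to\tE\cP\to\tE\cP'$ is a cofiber sequence. By \eqref{eq:euler}, the obstruction to lifting a point along $\cN_\cP(T)\to\cN_{\cP'}(T)$ lies in $\pi_0(D_H\wedge\Sph^E)(T)$. The nonempty fibers of this map are equivalent to
\begin{equation}\label{eq:layer}
\Omega^{\infty+1}(D_H\wedge\Sph^E)(T).
\end{equation}

\begin{lemma}\label{lem:orbit}
Let $E$ be an equivariant bundle on an orbit $q$, and suppose that $E^H$ has rank at least $c$ everywhere on $q^H$. Then $(D_H\wedge\Sph^E)(q)$ is $c$-connective.
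\end{lemma}

\begin{proof}
Let $\rho\colon q\to\Spec K$ be the quotient map. Since $\rho_*\simeq\rho_\sharp$, we may apply (S5) to $D_H\wedge\Th(E)$, viewed as a $G$-space over $K$. The space $(\bE W_J)_+\wedge D_H^J$ is $(\bE W_J)_+$ if $J$ is conjugate to $H$, and is contractible otherwise. Only the summand $(\bE W_H)_+\wedge_{W_H}\Th(E^H)$ remains. It is a colimit of Thom spaces of bundles of rank at least $c$ on smooth $K$-schemes. Morel's stable connectivity theorem \cite{MorelStable} finishes the proof.
\end{proof}

The next lemma is non-equivariant. Its map is the canonical map from $E\setminus0$ to $\cN$ for the trivial bundle of rank $r$.

\begin{lemma}\label{lem:freud}
For $r\ge2$, the unit $L_{\mathrm{mot}}(\AA^r\setminus0)\to\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}(\AA^r\setminus0)$ is a map of $(r-1)$-connective sheaves. It is an isomorphism on $\pi_{r-1}$, and its fiber is $(2r-3)$-connective.
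\end{lemma}

\begin{proof}
The statements in degrees at most $r-1$ are due to Morel \cite{Morel}; both sheaves $\pi_{r-1}$ are $\mathbf K^{MW}_r$. This settles the case $r=2$.

For $n\ge3$, \cite[Theorem 1]{ABH} says that the fiber of $S^{2n-1,n}\to\Omega_{\PP^1}S^{2n+1,n+1}$ is weakly $S^{4n-3,2n}$-cellular. In particular it is $(2n-3)$-connective. Take $n=r+m$ and apply $\Omega^m_{\PP^1}$, which lowers connectivity by at most $m$. The unit is the composite of the resulting maps for $m\ge0$.
\end{proof}

\begin{lemma}\label{lem:top}
Let $k$ be algebraically closed. Let $X$ be a smooth affine $G$-scheme of pure dimension $d\ge2$, and let $E$ have rank $d$ with $c_d(E)=0$ in $\CH_0(X)$. Let $\sigma$ be an invariant section with no zero on the non-free locus. Then the point of $\cN_{\{e\}}(X)$ defined by $\sigma$ lifts to $\cN(X)$. In particular $e(E)=0$.
\end{lemma}

\begin{proof}
The invariant sections vanishing on the non-free locus generate $E$ on the free locus. Adding a general one to $\sigma$, we may assume that the zero set $\Sigma$ of $\sigma$ is finite.

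Put $F=\bE G_+\wedge\Sph^E$. The obstruction $o\in\pi_0F(X)$ vanishes on $X\setminus\Sigma$, so it comes from a class with support in $\Sigma$. Since $\Sigma$ is a union of free orbits of rational points, $G\times X\to X$ contains a Nisnevich neighborhood of $\Sigma$. Over this neighborhood $G_+\wedge F\to F$ has a section. By excision, $o=\tr(z)$ is the transfer of a class
\[
z\in\pi_0(G_+\wedge F)(X)\simeq\pi_0F(G\times X)\simeq H^d(X,\mathbf K^{MW}_d(\det E))\simeq\CH_0(X).
\]
Here we used (S1), (S2), Morel's computation of $\pi_0$ of the sphere spectrum, and the vanishing of the sheaf $\mathbf I^{d+1}$ on $X$.

Restriction to $G\times X$ satisfies the usual identities $\res\circ\tr=\sum_gg$ and $\tr\circ g=\tr$. Thus $\sum_ggz=\res(o)=\pm c_d(E)=0$. Write $z=|G|z'$. Since $\CH_0(X)$ is torsion free, $\sum_ggz'=0$. Therefore $o=\tr(\sum_ggz')=0$.
\end{proof}

\section{Constructing equivariant finite morphisms}\label{sec:finite}

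Let $k'$ be obtained from $k$ by adjoining the $|G|$th roots of unity. We call a $k$-representation $M$ \emph{monomial} if it is the restriction of scalars of a sum of $k'$-representations induced from characters of subgroups. If $|G|$ divides $m$, raising the monomial coordinates to the power $m+1$ is equivariant. By Weil restriction we get an equivariant $k$-morphism $\psi_m\colon M\to M$. In suitable linear coordinates over $\bar k$ it is $(v_j)\mapsto(v_j^{m+1})$.

Let $G$ act on a field $L\supseteq k$ by $k$-automorphisms, with kernel $I$ and fixed field $K$. A \emph{linear model} is a $G$-scheme
\[
V=(\AA^b\times M)_L,
\]
where $G$ acts trivially on $\AA^b$ and $M$ is monomial with $M^I=0$.

\begin{lemma}\label{lem:model}
Let $X$ be a smooth $G$-scheme over a field $K_0\supseteq k$, and let $x$ be a point fixed set-theoretically by $G$. Put $L=\kappa(x)$, $I=G_x$ and $U=X^h_x$. There is an equivariant $K_0$-retraction $U\to\Spec L$. Over $L$, the scheme $U$ is an equivariant retract of the henselization at the origin of a linear model with $b=\dim U^I$.
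\end{lemma}

\begin{proof}
Lift a transcendence basis of $K/K_0$ to invariant functions near $x$. By Hensel's lemma this extends uniquely, hence equivariantly, to a coefficient field $L\subset\cO(U)$. Then $U$ is the henselization of a smooth $L$-scheme at a rational point. Averaging an $L$-linear section of $\mathfrak m\to\mathfrak m/\mathfrak m^2$ identifies $U$ with the henselization of its tangent space $N$, a semilinear representation of $G$.

Write $N=N^I\oplus N'$. Galois descent gives $N^I\simeq\AA^b_L$. The representation $N'$ is a quotient, and so a summand, of $L\otimes_kM_0$ for some finite-dimensional $k$-representation $M_0$ with $M_0^I=0$. It remains to embed $M_0$ in a monomial representation without $I$-invariants.

An irreducible $k'$-representation without $I$-invariants contains a nontrivial character $\chi$ of some cyclic subgroup $C\subseteq I$. It is then a summand of $\operatorname{Ind}_C^G\chi$. This induced representation has no $I$-invariants because $I$ is normal.
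\end{proof}

The following is our substitute for Gabber's lemma.

\begin{proposition}\label{prop:finite}
Let $V$ be a linear model. Let $f\colon X\to V$ be an affine equivariant Nisnevich neighborhood of the origin with $f^{-1}(0)=\{x\}$, and let $C\subset X^I$ be closed and nowhere dense. After replacing $X$ by an affine invariant open neighborhood of $x$, there is a finite equivariant $L$-morphism $\varphi\colon X\to V$ such that
\[
\varphi(x)=0,\qquad\varphi\text{ is \'etale at }x,\qquad\varphi^{-1}(0)\cap C\subseteq\{x\}.
\]
\end{proposition}

\begin{proof}
By Zariski's main theorem, $X$ is open in the normalization $\overline X$ of $V$ in $X$, which is finite over $V$. Choose an invariant function $g$ on $\overline X$ that vanishes on $\overline X\setminus X$ and not at $x$. Replace $X$ by $\{g\ne0\}$ and put $t=1/g$. Then $(f,t)\colon X\to V\times\AA^1$ is finite, and its image meets $0\times\AA^1$ in one point. So there is a polynomial $Q(v,t)$ over $L$ with
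\[
Q(f,t)=0\ \text{ on }X,\qquad Q(0,t)\neq0\ \text{ in }L[t].
\]
Let $e$ be the total degree of $Q$. Fix integers $a>e$ and $m>e$, with $m$ divisible by $|G|$.

The map $X^I\to\AA^b_L$ is \'etale, so the image of $C$ in $\AA^b_K$ lies in a proper closed subset. Choose $K$-linear coordinates on $\AA^b_K$ so that this subset contains none of the finitely many lines spanned by vectors with entries in $\mu_m\cup\{0\}$. Use these coordinates to extend $\psi_m$ to $V$. For $\lambda\in k^\times$, set
\[
\varphi=\lambda t^{am}f-\psi_m\circ f .
\]
This map is equivariant and sends $x$ to $0$. Its differential at $x$ is a nonzero multiple of $df$. Over $\overline L$, write $v_j$ for the coordinates of $f$ and put $s=\lambda^{1/m}t^a$. Then
\[
\varphi_j=-\prod_{\epsilon\in\mu_m\cup\{0\}}(v_j-\epsilon s).
\]
A point of $C\cap\varphi^{-1}(0)$ other than $x$ lies over one of the lines above, so it belongs to a finite set that does not depend on $\lambda$. At such a point some $v_j$ is nonzero, and $\lambda=v_j^m/t^{am}$. Hence $C\cap\varphi^{-1}(0)\subseteq\{x\}$ for all but finitely many $\lambda$.

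To prove that $\varphi$ is finite, we show that $t$ and the $v_j$ are integral over $\overline L[\varphi_1,\varphi_2,\dots]$ on each component of $X_{\overline L}$. Let $|\cdot|$ be a valuation of the function field, written multiplicatively, that is trivial on $\overline L$ and satisfies $|\varphi_j|\le1$ for all $j$. If $|t|\le1$, then also $|v_j|\le1$. So it suffices to rule out $|t|>1$.

Suppose that $|t|>1$. The elements $\epsilon s$ are at mutual distance $|s|>1$. For each $j$, exactly one factor of $\varphi_j$ therefore has value less than $|s|$, and the other $m$ factors have value $|s|$. Thus $|v_j-\epsilon_js|\le|s|^{-m}$ for some $\epsilon_j$. Put $Q_1(t)=Q((\epsilon_js)_j,t)$. Since $Q(v,t)=0$,
\[
|Q_1(t)|=|Q_1(t)-Q(v,t)|\le|s|^{e-1-m}<1 .
\]
On the other hand, $Q_1\in\overline L[t]$ is congruent to $Q(0,t)$ modulo $t^a$, and $\deg Q(0,t)<a$. So $Q_1$ is a nonzero polynomial, and $|Q_1(t)|=|t|^{\deg Q_1}\ge1$. This is a contradiction.
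\end{proof}

\section{Equivariant spectra over henselian local rings}\label{sec:local}

\begin{proposition}\label{prop:local}
Let $p$ be an orbit, let $F\in\SH^G(p)$, and let $n$ be an integer. Suppose that $\pi_nF(q)=0$ for every orbit $q\to p$. Then $\pi_nF(X^h_{Gx})=0$ for every smooth $G$-scheme $X$ over $p$ and every $x\in X$.
\end{proposition}

\begin{proof}
Put $U=X^h_{Gx}$, $I=G_x$ and $b=\dim(X^h_x)^I$. We argue by induction on $(|I|,b)$ in lexicographic order, for all $G$, $p$ and $F$ at once. By (S2) we may assume that $G$ fixes $x$ set-theoretically. By Lemma \ref{lem:model} we may then assume that $p=\Spec L$ and that $U$ is the henselization of a linear model $V$ at the origin.

A class in $\pi_nF(U)$ comes from some $\alpha\in\pi_nF(X)$, where $f\colon X\to V$ is as in Proposition \ref{prop:finite}. By induction, $\alpha$ vanishes on the henselization at every point outside $X^I$. If $b=0$, then $X^I=\{x\}$ and we put $C=\emptyset$. If $b>0$, induction also applies at the generic points of $X^I$. In that case $\alpha$ vanishes on a Nisnevich neighborhood of $X^I\setminus C$, for some closed nowhere dense $C$. In both cases, choose $\varphi$ by Proposition \ref{prop:finite}. Then $\alpha$ vanishes on the henselization at every point of $\varphi^{-1}(0)$ other than $x$.

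We now construct a transfer along $\varphi$. Choose an equivariant closed embedding $X\subset V\times V'$ over $\varphi$, where $V'$ is an equivariant vector bundle on $p$, and let $\nu$ be its normal bundle. Since $f$ is \'etale, $T_{X/p}$ is the pullback of the bundle $V$ from $p$. Since $X$ is affine, it follows that $\nu\oplus V\simeq V'\oplus V$. After replacing $V'$ by $V'\oplus V$, we may assume that $\nu\simeq V'$.

As $\varphi$ is finite, $X$ is closed in $V\times\PP(V'\oplus\cO)$ and is disjoint from $V\times\PP(V')$. Collapsing the complement of $X$ and applying purity gives a map
\[
V_+\wedge\Th(V')\simeq V_+\wedge\PP(V'\oplus\cO)/\PP(V')\longrightarrow\Th(\nu)\simeq X_+\wedge\Th(V').
\]
Cancelling $\Th(V')$, we get $c\colon\Sigma^\infty_+V\to\Sigma^\infty_+X$ in $\SH^G(p)$. This construction commutes with \'etale base change on $V$. We have $c^*\alpha=0$, because $\pi_nF(V)=\pi_nF(p)=0$.

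For a small enough Nisnevich neighborhood $V_1\to V$ of the origin, we have $X\times_VV_1=V_1\amalg X''$. Here the first summand is a Nisnevich neighborhood of $x$, and $\alpha|_{X''}=0$. The component $c_1\colon\Sigma^\infty_+V_1\to\Sigma^\infty_+V_1$ of $c$ is the collapse map of a section of $V_1\times V'\to V_1$. It is an equivalence, because the complement of that section in $V_1\times\PP(V'\oplus\cO)$ is a line bundle over $V_1\times\PP(V')$. Hence
\[
0=(c^*\alpha)|_{V_1}=c_1^*(\alpha|_{V_1})
\]
implies that $\alpha|_{V_1}=0$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $E$ be an equivariant bundle on a smooth $G$-scheme $X$, and let $x\in X$. Suppose that $\dim E_x^J\ge c$ for every conjugate $J$ of $H$ contained in $G_x$. Then $(D_H\wedge\Sph^E)(X^h_{Gx})$ is $c$-connective.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:model}, applied to the set-theoretic stabilizer of $x$, the scheme $U=X^h_{Gx}$ is the henselization of a smooth scheme over its closed orbit $p$. The identity of $E|_p$ lifts to an equivariant map $E|_p\times_pU\to E|_U$, which is an isomorphism by Nakayama's lemma. So $D_H\wedge\Sph^E$ is pulled back from $p$. Now apply Lemma \ref{lem:orbit} and Proposition \ref{prop:local} for each $n<c$.
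\end{proof}

\section{Patching equivariant vector bundles}\label{sec:patch}

In this section a finite group $W$ acts on an affine $k$-scheme $T$ of finite type, freely outside a closed invariant subscheme $Z$. Put $A=\cO(T)^W$.

\subsection{Extended bundles}
Fix an equivariant bundle $P_Z$ on $Z$. For an $A$-algebra $R$, let $\cM(R)$ be the groupoid of equivariant bundles on $T_R=T\otimes_AR$ together with an isomorphism over $Z_R$ to the pullback of $P_Z$. We use the same notation for $A$-schemes. An object of $\cM(R[t_1,\dots,t_n])$ is \emph{extended} if it is isomorphic to the pullback of an object of $\cM(R)$. We write $P(u)$ for the pullback of $P\in\cM(R[t])$ along $t\mapsto u$.

The functor $\cM$ is an \'etale stack and commutes with filtered colimits. It also satisfies Milnor patching along split surjections, since such squares stay cartesian after tensoring with $\cO(T)$ or $\cO(Z)$. For $h\in R$, the colimit of $R[w]\to R[w]\to\cdots$ under $w\mapsto hw$ is $R\times_{R_h}R_h[w]$. Therefore
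\begin{equation}\label{eq:dilation}
\colim_{w\mapsto hw}\cM(R[w])\simeq\cM(R)\times_{\cM(R_h)}\cM(R_h[w]).
\end{equation}

From now on $R$ is noetherian. The next lemma adapts the theorems of Quillen and Horrocks \cite{Quillen}.

\begin{lemma}\label{lem:horrocks}
\begin{enumerate}
\item If $P\in\cM(R[t])$ is extended Zariski locally on $\Spec R$, then it is extended.
\item The restrictions of an object of $\cM(\PP^1_R)$ to any two points of $\PP^1(k)$ are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $a\in R$ with $P(u+aw)\simeq P(u)$ over $R[u,w]$ form an ideal. Suppose that $P$ is extended over $R_h$. Then $P(u+w)$ and $P(u)$ are isomorphic over $R_h[u,w]$, by an isomorphism that is the identity at $w=0$. By \eqref{eq:dilation} for $R[u]$, the ideal contains a power of $h$. So it contains $1$, and we set $u=0$.

(2) After a change of coordinate it suffices to show that the restriction to $\AA^1_R$ is extended. By (1) we may assume that $R$ is local. If $Z_R$ is empty, then $T_R\to\Spec R$ is a $W$-torsor. Our object is then an ordinary vector bundle on $\PP^1_R$, and Horrocks' theorem says that it is trivial on $\AA^1_R$.

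Otherwise $Z_R$ contains all closed points of $T_R$, since these form one orbit. The bundle is then trivial on the closed fibers of $\PP^1\times T_R\to T_R$. By cohomology and base change it is the pullback of its direct image. The isomorphism over $\PP^1\times Z_R$ is then a pullback as well.
\end{proof}

For $K$-groups, the analogue of the next statement is due to van der Kallen \cite{vdK}. We need it for the bundles themselves.

\begin{proposition}\label{prop:patch}
If $P\in\cM(R[t_1,\dots,t_n])$ is extended \'etale locally on $\Spec R$, then it is extended.
\end{proposition}

\begin{proof}
Considering $P(tt_1,\dots,tt_n)$ over $R[t_1,\dots,t_n][t]$ reduces us to one variable. By Lemma \ref{lem:horrocks}.(1) we may assume that $R$ is local, with residue field $\kappa$. Then $P$ is extended over a standard \'etale algebra $R'=(R[s]/\pi)_h$, where $\pi$ is monic, $h\in R[s]$ and $R'\otimes\kappa\ne0$. We will pull $P$ back along a rational function on $\PP^1$ with poles on $\{\pi=0\}$, and extend it across the poles.

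Put $R_1=R[s,u]$, and consider $P(u+w/\pi)$ over $R_1[1/\pi][w]$. The \'etale map $\Spec R'\otimes_RR[s]_h\to\Spec R[s]_h$ has a diagonal section over $\{\pi=0\}$. Hence this divisor has a Nisnevich neighborhood $\Omega$ that is a scheme over $R'$. Over $\Omega$ with $\pi$ inverted, we have $P(u+w/\pi)\simeq P(u)$, by an isomorphism that is the identity at $w=0$. Gluing extends $P(u+w/\pi)$ to an object $\widetilde P(w)$ of $\cM(R_1[1/h][w])$ with $\widetilde P(0)=P(u)$.

By \eqref{eq:dilation}, for large $N$ the object $\widetilde P(h^Nw)$ extends to some $P'\in\cM(R_1[w])$, compatibly with an isomorphism $P'(0)\simeq P(u)$. Now apply \eqref{eq:dilation} to the ring $R_1[1/\pi]$. After increasing $N$, we get
\[
P'\simeq P(u+h^Nw/\pi)\quad\text{over }R_1[1/\pi][w].
\]
Write $h^N=q\pi+c$ with $\deg c<\deg\pi$, and substitute $w=t$ and $u=-tq$. Then $P'$ becomes an object on $\AA^1_{R[t]}$, with coordinate $s$, that is isomorphic to $P(tc/\pi)$ where $\pi\neq0$. The function $tc/\pi$ is regular on $\PP^1_{R[t]}\setminus\{\pi=0\}$ and vanishes at infinity. So the two objects glue to an object of $\cM(\PP^1_{R[t]})$.

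Since $h$ is not nilpotent in $\kappa[s]/\pi$, the image of $c$ in $\kappa[s]$ is nonzero. Choose $s_0\in k$ such that $c(s_0)$ and $\pi(s_0)$ are units, and put $a=c(s_0)/\pi(s_0)$. Lemma \ref{lem:horrocks}.(2), applied to $s_0$ and $\infty$, gives $P(at)\simeq P(0)$. As $a$ is a unit, $P$ is extended.
\end{proof}

\subsection{A sheaf of sections}
Let $E$ be an equivariant bundle on $T$, and let $\sigma$ be an invariant section with no zero on $Z$. For an \'etale $A$-algebra $R$ we define a simplicial set $\cR(R)$. Its $n$-simplices are the nowhere vanishing invariant sections $\tau$ of $E$ over $T_R\times\Delta^n$ such that:
\begin{itemize}
\item $\tau$ agrees with $\sigma$ on $Z_R\times\Delta^n$;
\item $E/\tau$ is extended as an object of $\cM(R[\Delta^n])$, where $P_Z=E|_Z/\sigma$.
\end{itemize}

\begin{proposition}\label{prop:sheaf}
The presheaf $\cR$ is the restriction to affine schemes of a sheaf on $T/W$.
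\end{proposition}

\begin{proof}
By \cite[\S\S2.3, 3.3]{AHW1}, it suffices to show that $\cR$ takes affine Nisnevich squares to homotopy cartesian squares.

Let $\cM'$ and $\cM$ be the stacks above for $P_Z=E|_Z/\sigma$ and $P_Z=E|_Z$, respectively. Choose an invariant linear form $\xi_Z$ on $E|_Z$ with $\xi_Z(\sigma)=1$. It defines a functor $\cM'\to\cM$, $P'\mapsto\cO\oplus P'$.

Let $\cM^+$ be the stack of pairs $(P,\tau)$, where $P\in\cM$ and $\tau$ is a nowhere vanishing invariant section extending $\sigma$. Over an affine base, $\xi_Z$ lifts to an invariant form $\xi$ with $\xi(\tau)=1$. Indeed, take any invariant lift $\xi_1$ and any invariant $\xi_2$ with $\xi_2(\tau)=1$, and put $\xi=\xi_1+(1-\xi_1(\tau))\xi_2$. Thus $(P,\tau)\simeq(\cO\oplus P/\tau,1)$. In particular, the pair is extended if and only if $P/\tau$ is.

Let $\cM_n(R)$ and $\cM_n^+(R)$ be the full subgroupoids of extended objects over $R[\Delta^n]$. By Proposition \ref{prop:patch} for $\cM$ and $\cM'$, both take Nisnevich squares to cartesian squares. The simplicial sets $\pi_0\cM_\bullet(R)$ and $\pi_0\cM^+_\bullet(R)$ are constant. Geometric realization preserves a homotopy pullback when $\pi_0$ of its base is a constant simplicial set \cite[Lemma 4.2.1]{AHW1}. Hence $|\cM_\bullet|$ and $|\cM^+_\bullet|$ take Nisnevich squares to cartesian squares. For the same reason, $\cR$ is the fiber over $E$ of $|\cM^+_\bullet|\to|\cM_\bullet|$.
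\end{proof}

\section{The equivariant splitting theorem for finite groups}\label{sec:proof}

We begin with a form of the standard bound on Nisnevich homotopy dimension; compare \cite[\S3]{CM}.

\begin{lemma}\label{lem:dim}
Let $Y$ be of finite type over $k$, and let $\cF$ be a sheaf on $Y$ whose stalks $\cF_y$ are $\delta(y)$-connective. Then $\cF(Y)\ne\emptyset$.
\end{lemma}

\begin{proof}
We prove the following by descending induction on $c\geq0$. If $\cF_y$ is $(\delta(y)-c)$-connective whenever $\delta(y)\ge c$, then $\cF$ has a section outside a closed subset of dimension less than $c$. This is clear for $c>\dim Y$, and the case $c=0$ is the lemma.

By induction there is a section $s$ outside a closed subset $C$ of dimension at most $c$. The stalks at the points of $C$ with $\delta=c$ are nonempty. After removing a closed subset of dimension less than $c$, we therefore find an \'etale map $Y'\to Y$ that is an isomorphism over $C$, and a section $s'$ on $Y'$.

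Induction applies to the sheaf of paths from $s$ to $s'$ on $Y'\setminus C$. It gives a path outside a closed subset $C'$ of dimension at most $c$. The closure of $C'$ in $Y'$ meets $C$ in dimension less than $c$. Remove this closure from $Y'$, and remove its intersection with $C$ from $Y$. Then $s$ and $s'$ glue.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $i\colon Y_0\to Y$ be a closed immersion of schemes of finite type over $k$. Let $\cR\to\cF$ be a map of sheaves on $Y$ such that:
\begin{enumerate}
\item $\cR$ has a section on an open neighborhood of $Y_0$;
\item for $y$ over $Y_0$, the stalk $\cF_y$ is $(\delta(y)+1)$-connective;
\item for all other $y$, the fibers of $\cR_y\to\cF_y$ are $\delta(y)$-connective.
\end{enumerate}
Then $\pi_0\cR(Y)\to\pi_0\cF(Y)$ is surjective.
\end{lemma}

\begin{proof}
Let $\cS$ be the fiber of $\cR\to i_*i^{-1}\cR$ over the section given by (1). Its stalks are contractible over $Y_0$ and agree with those of $\cR$ elsewhere. The fiber of $\cS\to\cF$ over any global section therefore satisfies the hypothesis of Lemma \ref{lem:dim}.
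\end{proof}

\subsection{The metastable case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We prove both parts at once. For (1), put $\partial X=\emptyset$. For (2), replace $X$ by $X\times\AA^1$, on which $E$ is metastable. Let $\partial X$ be the union of the fibers over $0$ and $1$, and let $\beta$ be the section over $\partial X$ formed by the two given sections. We show that every component of the fiber of $\cN(X)\to\cN(\partial X)$ over $\gamma_\beta$ comes from a nowhere vanishing invariant section extending $\beta$. In case (2) this fiber is the space of paths between the two given points, by $\AA^1$-invariance, so the theorem follows.

\textbf{Step 1: the stratification.}
List the subgroups up to conjugacy as $H_1,\dots,H_l$, in non-increasing order of cardinality. Let $\cP_a$ be the family of conjugates of the $H_j$ with $j>a$. Let $X_a$ be the reduced closed subscheme of points whose stabilizer is not in $\cP_a$. Put $Y=X/G$ and $Y_a=X_a/G$. Define a sheaf $\cN_a$ on $Y$ by
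\[
\cN_a(Y')=\operatorname{fib}_{\gamma_\beta}\big(\cN_{\cP_a}(X\times_YY')\longrightarrow\cN_{\cP_a}(\partial X\times_YY')\big).
\]
A nowhere vanishing invariant section over $X_a$ that agrees with $\beta$ on $X_a\cap\partial X$ defines a point of $\cN_a(Y)$. We show by induction on $a$ that every component of $\cN_a(Y)$ arises in this way. For $a=0$ the space is contractible and $X_0$ is empty. For $a=l$ we get the desired statement.

Let $\gamma\in\cN_a(Y)$. By induction, its image in $\cN_{a-1}(Y)$ comes from a section over $X_{a-1}$. Glue this section to $\beta$ and extend the result to an invariant section $\sigma$ of $E$ on $X$. Let $\cF$ be the fiber of $\cN_a\to\cN_{a-1}$ over the point defined by $\sigma$. Then $\gamma$ lifts to $\cF(Y)$.

\textbf{Step 2: sections on the next stratum.}
Put $H=H_a$, $W=N_G(H)/H$ and $T=X^H$. Let $X'$ be the union of $X_{a-1}$ and the fixed loci of the other conjugates of $H$. Let $Z$ be the union of the scheme-theoretic intersections $T\cap X'$ and $T\cap\partial X$. The first of these is supported on $T\cap X_{a-1}$. The group $W$ acts freely on $T\setminus X_{a-1}$, and the quotient is the smooth scheme $S=Y_a\setminus Y_{a-1}$.

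Let $\cR$ be the direct image along $T/W\to Y$ of the sheaf that Proposition \ref{prop:sheaf} attaches to $(T,Z,E^H,\sigma|_T)$. If $\tau$ is a simplex of $\cR$, then $\tau-\sigma$ vanishes on $T\cap X'$. So it extends by zero to a section $\theta$ over $X_a=T\cup X'$. The section
\begin{equation}\label{eq:spread}
\sigma+\sum_{g\in G/N_G(H)}g\theta
\end{equation}
over $X_a$ is invariant and nowhere vanishing. It equals $\sigma$ over $X_{a-1}$ and over $X_a\cap\partial X$. Since the sheaves $\cN_\cP$ are $\AA^1$-invariant, this defines a map
\[
\cR\longrightarrow\cF .
\]
As $Y$ is affine, every component of $\cR(Y)$ contains an actual section over $T$. So it suffices to show that $\pi_0\cR(Y)\to\pi_0\cF(Y)$ is surjective. We apply Lemma \ref{lem:lift} with $Y_0=Y_{a-1}$. Its first hypothesis holds because $\sigma$ has no zero near $X_{a-1}$.

\textbf{Step 3: the stalks.}
Let $y$ be a point of an \'etale $Y$-scheme, let $x$ be a point above it in the pullback of $X$, and let $U$ be the henselization along $Gx$. Note that $\delta(y)\le d_x$. Put $\partial U=U\times_X\partial X$. If $\partial U$ is nonempty, the projection along $\AA^1$ gives a retraction $U\to\partial U$, and $E|_U$ is pulled back along it.

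\begin{claim}\label{claim:boundary}
Let $y$ lie over $Y_{a-1}$. Suppose that $\dim E_x^J\ge c$ for all conjugates $J$ of $H$ contained in $G_x$. Then $\cF_y$ is $(c-1)$-connective.
\end{claim}

\begin{proof}
The stalk contains the point given by $\sigma$. By \eqref{eq:layer}, it is $\Omega^{\infty+1}$ of the fiber of
\[
(D_H\wedge\Sph^E)(U)\longrightarrow(D_H\wedge\Sph^E)(\partial U).
\]
This map has a section, so its fiber is a summand of its source. The source is $c$-connective by Corollary \ref{cor:local}.
\end{proof}

\begin{claim}\label{claim:interior}
Let $y$ lie over $S$, and suppose that $r=r_x\ge2$. Then the fibers of $\cR_y\to\cF_y$ are $(2r-3)$-connective. If $\partial U=\emptyset$, the map is an isomorphism on $\pi_i$ for $i\le r-1$.
\end{claim}

\begin{proof}
We may assume that $G_x=H$. The scheme $O=U^H/W$ is a henselian local scheme of an \'etale $S$-scheme. The bundle $E^H$ descends to a trivial bundle of rank $r$ on $O$.

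Suppose first that $\partial U=\emptyset$. The stalk of $\cN_{a-1}$ is contractible. By (S1), $\cF_y$ is the value of $\cN_{\cP_a}$ on $U\times_XX_a=G\times^{N_G(H)}U^H$. Over $U^H$ all stabilizers lie in $H$, and $\cP_a$ contains exactly the proper subgroups among the subgroups of $H$. Apply (S2) and (S4) to the map $(E\setminus0)_+\to S^0$. They identify $\cN_{\cP_a}$, as a sheaf on smooth $O$-schemes, with the non-equivariant sheaf $\cN$ of the trivial bundle of rank $r$. The identification respects the points defined by sections.

By Lindel's theorem, all vector bundles on $O\times\Delta^n$ are trivial. Hence $\cR_y$ is the whole simplicial set $(\AA^r\setminus0)(O\times\Delta^\bullet)$. By \cite[\S4.2]{AHW2}, this is $L_{\mathrm{mot}}(\AA^r\setminus0)(O)$. So $\cR_y\to\cF_y$ is a stalk of the map of Lemma \ref{lem:freud}, and the claim follows.

Now suppose that $\partial U\neq\emptyset$. Let $\partial O\subset O$ be the corresponding closed subscheme, with its retraction $\rho$. Choose the trivialization so that $\rho^*\beta$ is the first basis vector $e_1$. By Lindel's theorem, $GL_r$ acts transitively on both sides of
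\[
(\AA^r\setminus0)(O\times\Delta^\bullet)\longrightarrow(\AA^r\setminus0)(\partial O\times\Delta^\bullet).
\]
The map between the two simplicial groups is surjective, so the displayed map is a Kan fibration. A simplex of its strict fiber over $e_1$ has the form $ge_1$. Replacing $g$ by $g\cdot\rho^*(g|_{\partial O})^{-1}$, we may assume that $g|_{\partial O}=1$. So the simplex lies in $\cR_y$, and $\cR_y$ is the fiber of the displayed map.

Let $\Phi$ be the fiber of the map in Lemma \ref{lem:freud}. The space $\cF_y$ is connected, being the fiber of a map of connected spaces that has a section. The fiber of $\cR_y\to\cF_y$ is the fiber of $\Phi(O)\to\Phi(\partial O)$. This is a map of $(2r-3)$-connective spaces that has a section, so its fiber is $(2r-3)$-connective.
\end{proof}

\textbf{Step 4: conclusion.}
If $y$ lies over $Y_{a-1}$, the conjugates of $H$ in $G_x$ are proper subgroups. By (M2) we may take $c=d_x+2$ in Claim \ref{claim:boundary}, so $\cF_y$ is $(\delta(y)+1)$-connective. If $y$ lies over $S$, then (M1) and Claim \ref{claim:interior} show that the fibers of $\cR_y\to\cF_y$ are $\delta(y)$-connective. Outside $Y_a$ both stalks are contractible. Lemma \ref{lem:lift} completes the induction.
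\end{proof}

\subsection{The case of top rank}

\begin{proof}[Proof of Theorem \ref{thm:murthy}]
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear. Assume (3), and use the notation of Steps 1 and 2 with $\partial X=\emptyset$. Suppose by induction that $\sigma$ is an invariant section with no zero on $X_{a-1}$. By \eqref{eq:spread}, it suffices to find a nowhere vanishing $W$-invariant section of $E^H$ on $T$ that agrees with $\sigma$ on $Z$.

We may treat each $W$-orbit of components of $T$ separately. On components contained in $X_{a-1}$ we keep $\sigma$. So assume that $T$ has pure dimension $d$, that $W$ acts generically freely, and that $E^H$ has rank $r\ge d$. The invariant sections vanishing on $Z$ generate $E^H$ outside $Z$. If $r>d$, adding a general one to $\sigma$ gives the required section.

Suppose that $r=d$. Then $d\ge2$, since (3) excludes $d=0$ and the hypothesis excludes $d=1$. The hypothesis on divisors gives $\dim Z\le d-2$. Perform Steps 1--3 for the group $W$, the scheme $T$, the bundle $E^H$ and the trivial subgroup, but keep the present scheme structure on $Z$. This does not affect the two claims, whose proofs use neither (M1) nor (M2). We obtain a map $\cR\to\cF$ of sheaves on $T/W$, and $\cF$ has a global section by Lemma \ref{lem:top}.

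Consider the composite $\cR\to\tau_{\le d-1}\cF$ with the Postnikov truncation. Outside $Z/W$ its fibers have $d$-connective stalks, by Claim \ref{claim:interior}. Over $Z/W$ the stalks of its target are $(d-1)$-connective by Claim \ref{claim:boundary}, and $d-1\ge\dim Z+1$. By Lemma \ref{lem:lift}, the space $\cR(T/W)$ is nonempty. Any of its vertices is the required section.
\end{proof}

\end{document}
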